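\documentclass{amsart}
\usepackage{amsmath}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\LCS}{LCS}

\title[The Zero-Rate Threshold for Deletions]
{The Zero-Rate Threshold for Adversarial Deletions \\ over Large Alphabets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The zero-rate threshold $p^*(k)$ is the supremum of the fractions of worst-case deletions that can be corrected by codes of positive rate over $k$ letters. Bukh, Guruswami and H\aa stad showed that $p^*(k) \geq 1 - 2/(k+\sqrt{k})$, and Guruswami, He and Li showed that $p^*(k) \leq 1-(1+2\delta_0)/k$ for a very small constant $\delta_0>0$. We prove that $p^*(k) \leq 1 - 2/(k+k^{2/3})$ for every $k \geq 2$. It follows that $p^*(k) = 1-(2+o(1))/k$, and that the binary threshold lies between $0.4142$ and $0.4425$. The proof also bounds from below the expected length of a longest common subsequence of two independent samples from any ergodic source.
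\end{abstract}

\maketitle

\section{Introduction}

A basic question about deletion codes, which go back to Levenshtein \cite{lev}, is how large a fraction of the letters an adversary may delete before communication at a positive rate becomes impossible. For an alphabet of $k$ letters this fraction is called the zero-rate threshold, and is written $p^*(k)$ (precise definitions follow). The adversary can always delete everything except the most frequent letter, so $p^*(k) \leq 1-\frac1k$. Bukh and Guruswami \cite{bg} constructed codes which show that $p^*(k) \geq 1-\frac{2}{k+1}$, and together with H\aa stad \cite{bgh} they raised this to $1-\frac{2}{k+\sqrt{k}}$. The trivial upper bound was first improved in $2021$ by Guruswami, He and Li \cite{ghl}, who obtained $1-\frac{1+2\delta_0}{k}$ for a very small absolute constant $\delta_0>0$. To our knowledge these are the best bounds to date. For large $k$ they place $k(1-p^*(k))$ between $1+2\delta_0$ and $2$, and leave its asymptotic value open.

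We show that this value is $2$, so the codes of \cite{bg,bgh} have asymptotically the best possible deletion tolerance. In fact $p^*(k) \leq 1-\frac{2}{k+k^{2/3}}$ for every $k \geq 2$ [Theorem~\ref{thm:threshold}]. For binary codes this brings the upper bound down from $\frac12-\delta_0$ to $0.4425$, against the lower bound $\sqrt{2}-1 = 0.4142\ldots$ The main step is a result about random words: two independent samples of length $n$ from an ergodic source have, in expectation, a common subsequence of length at least $\big(\frac{2}{k+k^{2/3}}-o(1)\big)n$ [Theorem~\ref{thm:source}].

One step of our proof resembles the token count which Atkins and McDiarmid \cite{am} use for agreement forests. They cut each of several trees into parts, give each leaf a \emph{token} recording which part of each tree it lies in, and compare the number of leaves with the number of tokens. We cut the three alignment grids of three words along the level curves of suitable height functions, and give a token to each triple of positions. The fact that three such heights determine a point is the idea behind a lemma of Beame and Huynh-Ngoc \cite{bh}, that among any three permutations of $m$ letters some two have a common subsequence of length at least $m^{1/3}$. Bukh and Zhou \cite{bz} extended that lemma to words with repeated letters. What we add is a tournament on the occurrences of each letter. The number of tokens bounds the number of its cyclic triples from above, while the absence of long common subsequences bounds its scores, and so forces many cyclic triples.

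The next three subsections introduce codes, the excess of a pair of words, and sources.

\subsection{Words and Codes}

Throughout, $k \geq 2$ is a fixed integer, $[k] = \{1,\ldots,k\}$, and $x_+ = \max(x,0)$. A \emph{word} is a finite sequence of letters from $[k]$, and $|u|$ is the length of the word $u$. For a finite or infinite sequence $u$, we write $u(i,j]$ for the word formed by the letters in positions $i+1,\ldots,j$. Such a word is a \emph{subword} of $u$; it is empty if $i=j$. A \emph{subsequence} is obtained by deleting any set of positions. Let $\LCS(u,v)$ be the greatest length of a common subsequence of $u$ and $v$. We shall often use the following evident facts without comment.

\begin{prop}
\label{prop:basic}
For any words $u,u',v,v'$,
	$$ \LCS(uu',vv') \geq \LCS(u,v) + \LCS(u',v'). $$
Adding one letter at either end of $u$ increases $\LCS(u,v)$ by $0$ or $1$.
\end{prop}

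A \emph{code} of length $n$ is a set $C \subseteq [k]^n$ with $|C| \geq 2$. Let $\LCS(C)$ be the maximum of $\LCS(u,v)$ over distinct $u,v \in C$. Every codeword can be recovered after any $d$ deletions if and only if $\LCS(C) < n-d$.

\begin{defn}
\label{def:threshold}
The \emph{zero-rate threshold} $p^*(k)$ is the supremum of those $p$ for which there is an $R>0$ such that, for infinitely many $n$, some code $C \subseteq [k]^n$ satisfies
	$$ |C| \geq 2^{Rn} \qquad \mbox{and} \qquad \LCS(C) < (1-p)n. $$
\end{defn}

The following is proved in \cite{bgh}.

\begin{prop}
\label{prop:bgh}
For every $k \geq 2$, we have $p^*(k) \geq 1 - \frac{2}{k+\sqrt{k}}$.
\end{prop}

\subsection{Excess}

We shall need to compare subwords of unequal lengths. The next definition is a variant of the \emph{span} used in \cite{bg,bgh}.

\begin{defn}
\label{def:excess}
For $\alpha \geq 0$, the \emph{$\alpha$-excess} of two words $u$ and $v$ is
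	$$ D_\alpha(u,v) \; := \; \max \Big\{ \LCS(u',v') - \alpha \big( |u'|+|v'| \big) \Big\}, $$
where $u'$ ranges over the subwords of $u$ and $v'$ over the subwords of $v$.
\end{defn}

Taking empty subwords shows that $D_\alpha(u,v) \geq 0$.

\subsection{Sources}

Let $S$ be the shift on $[k]^{\N}$, which removes the first letter of a sequence. A \emph{source} is an $S$-invariant Borel probability measure $\nu$ on $[k]^{\N}$. It is \emph{ergodic} if every $S$-invariant measurable function is almost surely constant.

\begin{defn}
\label{def:gamma}
Let $\xi$ and $\eta$ be independent samples from a source $\nu$. Define
	$$ \gamma_n(\nu) := \tfrac{1}{n}\, \E\big[ \LCS\big(\xi(0,n],\eta(0,n]\big) \big] \qquad \mbox{and} \qquad \gamma(\nu) := \lim_{n \rightarrow \infty} \gamma_n(\nu). $$
\end{defn}

The limit exists because $n\gamma_n(\nu)$ is superadditive. We use three classical theorems (see \cite{walters}, and \cite{kingman} for the second).
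\begin{itemize}
\item \emph{(Birkhoff)} If $\nu$ is ergodic, then for $\nu$-almost every $\xi$ and every $w \in [k]^L$, the proportion of $d \in [W]$ with $\xi(d,d+L]=w$ tends, as $W \rightarrow \infty$, to the $\nu$-probability that a sequence begins with $w$.
\item \emph{(Kingman)} Let $T$ be a measure-preserving map of a probability space, and let $Z_1,Z_2,\ldots$ be non-negative random variables with $Z_m/m$ uniformly bounded and $Z_{m+m'} \geq Z_m + Z_{m'} \circ T^m$. Then $Z_m/m$ converges almost surely.
\item \emph{(Ergodic decomposition)} Every source $\mu$ can be written as $\int \nu \, d\pi(\nu)$, for a probability measure $\pi$ on the ergodic sources.
\end{itemize}

\subsection{Main Theorems}

From now on, let
	$$ \lambda_k := \frac{2}{k+k^{2/3}}. $$

\begin{thm}
\label{thm:threshold}
For every $k \geq 2$,
	$$ 1 - \frac{2}{k+\sqrt{k}} \; \leq \; p^*(k) \; \leq \; 1 - \frac{2}{k+k^{2/3}}. $$
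In particular, $p^*(k) = 1 - \frac{2}{k} + O(k^{-4/3})$ as $k \rightarrow \infty$.
\end{thm}

The lower bound is Proposition~\ref{prop:bgh}. For the upper bound we must find, in any code of positive rate, two codewords with a common subsequence of length about $\lambda_k n$. This is done in Lemma~\ref{lem:codes}, using the following theorem.

\begin{thm}
\label{thm:source}
Every ergodic source $\nu$ on $k$ letters satisfies $\gamma(\nu) \geq \lambda_k$.
\end{thm}

For this it suffices to show two things. A large family of words cannot have small pairwise $\alpha$-excess if $\alpha<\lambda_k/2$, while independent samples from $\nu$ do have small $\alpha$-excess if $\alpha=\gamma(\nu)/2$. These are Lemmas~\ref{lem:excess} and~\ref{lem:samples} respectively.

Some numerical values are shown in Figure~\ref{tab:values}. We do not determine $p^*(k)$ exactly for any single $k$. We also note that Guruswami, He and Li bound the size of a binary code beyond their threshold by $2^{(\log n)^{O(1)}}$, whereas our argument gives only $2^{o(n)}$ beyond ours.

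\begin{figure}[ht]
$$ \begin{array}{c|c|c|c}
k & \mbox{lower bound \cite{bgh}} & \mbox{new upper bound} & 1-1/k \\ \hline
2 & 0.4142 & 0.4425 & 0.5000 \\
3 & 0.5773 & 0.6064 & 0.6667 \\
4 & 0.6666 & 0.6933 & 0.7500 \\
8 & 0.8153 & 0.8334 & 0.8750 \\
64 & 0.9722 & 0.9750 & 0.9844
\end{array} $$
\caption{Bounds on $p^*(k)$ for some small alphabets.}
\label{tab:values}
\end{figure}

\section{Upper Bound for the Weight of Cyclic Triples}
\label{sec:tokens}

This section contains the token count. Fix $\alpha \geq 0$, $D \geq 0$ and words $w_1,\ldots,w_N \in [k]^n$, where $N \geq 3$, such that
	\begin{equation}
	\label{eq:hyp}
	D_\alpha(w_s,w_t) \leq D \qquad \mbox{for all } s \neq t.
	\end{equation}
A \emph{place} is a pair $(s,i) \in [N] \times [n]$, and its \emph{letter} is the $i$th letter of $w_s$. Let $P_s = \{s\} \times [n]$ be the set of places of $w_s$.

\begin{defn}
\label{def:height}
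For $s \neq t$ and integers $0 \leq i,j \leq n$, define the \emph{height}
	$$ h_{st}(i,j) \; := \; \max_{0 \leq i_0 \leq i, \;\, 0 \leq j_0 \leq j} \Big\{ \alpha(i_0+j_0) + \LCS\big( w_s(i_0,i],\, w_t(j_0,j] \big) \Big\}. $$
For places $x=(s,i)$ and $y=(t,j)$ with $s \neq t$, the \emph{share} of $x$ against $y$ is
	$$ \sigma(x,y) \; := \; \frac{h_{st}(i,j)-h_{st}(i-1,j)}{2} + \frac{h_{st}(i,j-1)-h_{st}(i-1,j-1)}{2}. $$
\end{defn}

Notice that $h_{ts}(j,i) = h_{st}(i,j)$.

\begin{lem}
\label{lem:height}
Let $s \neq t$.
\begin{enumerate}
\item[(a)] The function $h_{st}$ is non-decreasing in each variable. Hence all shares are non-negative.
\item[(b)] For all $i$ and $j$, we have $0 \leq h_{st}(i,j) - \alpha(i+j) \leq D$.
\item[(c)] If $x \in P_s$ and $y \in P_t$ have the same letter, then $\sigma(x,y)+\sigma(y,x) \geq 1$.
\item[(d)] For each $y \in P_t$, we have $\sum_{x \in P_s} \sigma(x,y) \leq \alpha n + D$.
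\end{enumerate}
\end{lem}
\begin{proof}
Increasing $i$ or $j$ enlarges the range of $(i_0,j_0)$ and does not decrease any term of the maximum. This gives (a). The lower bound in (b) comes from $(i_0,j_0)=(i,j)$. For the upper bound, \eqref{eq:hyp} shows that each term is at most
	$$ \alpha(i_0+j_0) + \alpha(i-i_0+j-j_0) + D = \alpha(i+j)+D. $$

Now let $x=(s,i)$ and $y=(t,j)$. Adding the two shares gives
	$$ \sigma(x,y)+\sigma(y,x) = h_{st}(i,j) - h_{st}(i-1,j-1). $$
If $x$ and $y$ have the same letter, then this letter can be appended to the common subsequence in an optimal term for $h_{st}(i-1,j-1)$. So the right side is at least $1$, which is (c). Finally, the sum in (d) telescopes to the average of $h_{st}(n,j')-h_{st}(0,j')$ over $j' \in \{j-1,j\}$. By (b), each of these differences is at most $\alpha n + D$.
\end{proof}

Define the \emph{weight} of an ordered triple of places, taken from three different words, to be
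	$$ \omega(x,y,z) := \sigma(x,y)\,\sigma(y,z)\,\sigma(z,x). $$
It is unchanged when $x,y,z$ are permuted cyclically. The next lemma bounds the total weight. It is convenient to let the tokens be points of $\R^3$, and to count them by volume.

\begin{lem}[Token Lemma]
\label{lem:token}
For any distinct $r,s,t \in [N]$,
	$$ \sum_{x \in P_r} \sum_{y \in P_s} \sum_{z \in P_t} \Big( \omega(x,y,z) + \omega(z,y,x) \Big) \; \leq \; 2 \big( \alpha n + \tfrac{3}{2} D \big)^3. $$
\end{lem}
\begin{proof}
We may take $(r,s,t)=(1,2,3)$. Extend $h_{12}$, $h_{23}$ and $h_{31}$ to $[0,n]^2$ by bilinear interpolation on each unit square. Parts (a) and (b) of Lemma~\ref{lem:height} remain true for the extensions. Fix $\eps>0$, put $\beta = \alpha+\eps$, and for $st \in \{12,23,31\}$ let
	$$ g_{st}(a,b) := h_{st}(a,b) + \eps(a+b). $$
Then $g_{st}$ is strictly increasing in each variable, and $0 \leq g_{st}(a,b) - \beta(a+b) \leq D$. The \emph{token} of a point $a=(a_1,a_2,a_3) \in [0,n]^3$ is
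	$$ \tau(a) := \big( g_{12}(a_1,a_2), \; g_{23}(a_2,a_3), \; g_{31}(a_3,a_1) \big). $$

\emph{Step 1: distinct points have distinct tokens.} Suppose that $\tau(a)=\tau(a')$ with $a \neq a'$. By symmetry we may assume that $a_1<a_1'$. The first coordinates of the tokens agree, so $a_2>a_2'$. The second coordinates then give $a_3<a_3'$, and the third give $a_1>a_1'$. This is a contradiction.

\emph{Step 2: the set of tokens has small volume.} Let $M$ be the linear map $a \mapsto (a_1+a_2,\,a_2+a_3,\,a_3+a_1)$, which has determinant $2$. We have $\tau(a) = M(\beta a) + e$ for some $e \in [0,D]^3$. Each coordinate of $M^{-1}e$ is half of the sum of two coordinates of $e$ minus the third, and so lies in $[-D/2,\,D]$. Therefore every token lies in the image under $M$ of the cube $[-D/2,\,\beta n+D]^3$. This image has volume
	\begin{equation}
	\label{eq:volume}
	2 \big( \beta n + \tfrac32 D \big)^3.
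	\end{equation}

\emph{Step 3: each triple of places uses up volume.} Let $x=(1,i_1)$, $y=(2,i_2)$ and $z=(3,i_3)$, and let $Q$ be the open unit cube $\prod_{l=1}^3 (i_l-1,i_l)$. On $Q$ the map $\tau$ is polynomial. Writing $\partial_l$ for the derivative with respect to $a_l$, its Jacobian determinant is
	$$ \det \begin{pmatrix} \partial_1 g_{12} & \partial_2 g_{12} & 0 \\ 0 & \partial_2 g_{23} & \partial_3 g_{23} \\ \partial_1 g_{31} & 0 & \partial_3 g_{31} \end{pmatrix}
	= \partial_1 g_{12} \, \partial_2 g_{23} \, \partial_3 g_{31} + \partial_2 g_{12} \, \partial_3 g_{23} \, \partial_1 g_{31}. $$
All six derivatives are positive. Since $g_{12}$ is bilinear on the relevant square, $\partial_1 g_{12}$ depends only on $a_2$, and its mean over $(i_2-1,i_2)$ is $\sigma(x,y)+\eps$. In the same way $\partial_2 g_{23}$ depends only on $a_3$ and has mean $\sigma(y,z)+\eps$, while $\partial_3 g_{31}$ depends only on $a_1$ and has mean $\sigma(z,x)+\eps$. The three factors depend on different variables, so the integral over $Q$ of their product is the product of their means. This is at least $\omega(x,y,z)$.

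Likewise, the factors of the second product depend only on $a_1$, $a_2$ and $a_3$ respectively, and have means $\sigma(y,x)+\eps$, $\sigma(z,y)+\eps$ and $\sigma(x,z)+\eps$. So the second product has integral at least $\omega(z,y,x)$. By Step 1 and the change of variables formula, $\tau(Q)$ has volume at least $\omega(x,y,z)+\omega(z,y,x)$.

By Step 1 again, the sets $\tau(Q)$ for different triples are disjoint. Hence the sum in the lemma is at most \eqref{eq:volume}, and we let $\eps \rightarrow 0$.
\end{proof}

A set of three words can be ordered in six ways, which fall into two classes of three under cyclic permutation. Summing Lemma~\ref{lem:token} over all such sets therefore gives
	\begin{equation}
	\label{eq:total}
	\sum_{x,y,z} \omega(x,y,z) \; \leq \; 6 \binom{N}{3} \big( \alpha n + \tfrac32 D \big)^3 \; \leq \; N^3 \big( \alpha n + \tfrac32 D \big)^3,
	\end{equation}
where the sum is over all ordered triples of places from three different words.

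\section{Lower Bound for the Excess}

Lemma~\ref{lem:excess} below is the first of the two ingredients of Theorem~\ref{thm:source}. We obtain it by setting \eqref{eq:total} against a lower bound on the weight of cyclic triples in a tournament.

\begin{defn}
A \emph{fractional tournament} on a finite set $V$ is a function $q : V^2 \rightarrow [0,1]$ such that $q(x,y)+q(y,x)=1$ for all $x,y \in V$. In particular $q(x,x)=\frac12$. The \emph{score} of $y$ is $d(y) := \sum_{x \in V} q(x,y)$.
\end{defn}

The proof of the next lemma combines the formula of Kendall and Babington Smith \cite{kbs} for the number of cyclic triples with the easy half of Landau's condition on scores \cite{landau}. We include the short derivations of both.

\begin{lem}
\label{lem:tournament}
Let $q$ be a fractional tournament on a set $V$ of size $m$, and let $A \geq 0$. If every score is at most $A$, then
	$$ \sum_{(x,y,z) \in V^3} q(x,y)\,q(y,z)\,q(z,x) \; \geq \; (m-A)_+^3. $$
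\end{lem}
\begin{proof}
Let $K$ denote the left side, and put $\rho = m-A$. We may assume that $\rho>0$. The mean score is $m/2$, so $A \geq m/2$ and $2\rho \leq m$.

An oriented triangle either is cyclic or has exactly one sink. Orienting the three sides independently, with probabilities given by $q$, we see that
	\begin{align*}
	1 = {} & q(x,y)q(y,z)q(z,x) + q(y,x)q(z,y)q(x,z) \\
	& + q(y,x)q(z,x) + q(x,y)q(z,y) + q(x,z)q(y,z).
	\end{align*}
This is a polynomial identity in $q(x,y)$, $q(y,z)$ and $q(z,x)$, so it also holds when some of $x,y,z$ coincide. Summing over $V^3$ gives
	\begin{equation}
	\label{eq:kendall}
	2K = m^3 - 3\sum_{y \in V} d(y)^2.
	\end{equation}

For $0 \leq \theta \leq A$ let $\phi(\theta) = \sum_y (d(y)-\theta)_+$, so that $\sum_y d(y)^2 = 2\int_0^A \phi(\theta)\,d\theta$. Suppose that exactly $r$ scores exceed $\theta$. The sum of these scores is at most $r^2/2 + r(m-r)$, and it is also at most $rA$. Hence
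	\begin{equation}
	\label{eq:phi}
	\phi(\theta) \leq r(m-\theta) - \tfrac12 r^2 \qquad \mbox{and} \qquad \phi(\theta) \leq r(A-\theta).
	\end{equation}
The first inequality always gives $\phi(\theta) \leq \frac12 (m-\theta)^2$.

For $m-2\rho \leq \theta \leq A$ we claim that $\phi(\theta) \leq 2\rho(A-\theta)$. If $r \leq 2\rho$, this follows from the second inequality in \eqref{eq:phi}. Otherwise $r > 2\rho \geq m-\theta$. The first bound in \eqref{eq:phi} is decreasing in $r$ for $r \geq m-\theta$, so it is at most $2\rho(m-\theta)-2\rho^2 = 2\rho(A-\theta)$. This proves the claim.

Since $m-2\rho = A-\rho$, we conclude that
	\begin{align*}
	\sum_{y \in V} d(y)^2
	& \leq \int_0^{m-2\rho} (m-\theta)^2 \, d\theta + 4\rho \int_{A-\rho}^{A} (A-\theta) \, d\theta \\
	& = \frac{m^3-8\rho^3}{3} + 2\rho^3 \; = \; \frac{m^3-2\rho^3}{3}.
	\end{align*}
Substituting this in \eqref{eq:kendall} gives $K \geq \rho^3$.
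\end{proof}

\begin{lem}
\label{lem:excess}
Let $N \geq 3$, $n \geq 1$ and $\alpha,\delta \geq 0$. If $w_1,\ldots,w_N \in [k]^n$ satisfy $D_\alpha(w_s,w_t) \leq \delta n$ for all $s \neq t$, then
	$$ k \left( \frac1k - \alpha - \delta - \frac1N \right)_+^3 \; \leq \; \left( \alpha + \frac{3\delta}{2} \right)^3 + \frac{3}{N}. $$
\end{lem}
\begin{proof}
We use the notation of Section~\ref{sec:tokens}, with $D=\delta n$. For each letter $c \in [k]$, let $V_c$ be the set of places with letter $c$. Define a fractional tournament on $V_c$ by
	$$ q(x,y) := \begin{cases} \dfrac{\sigma(x,y)}{\sigma(x,y)+\sigma(y,x)} & \mbox{if $x$ and $y$ belong to different words,} \\[3mm] \frac12 & \mbox{otherwise.} \end{cases} $$
In the first case the denominator is at least $1$ by Lemma~\ref{lem:height}(c), so $q(x,y) \leq \sigma(x,y)$. By Lemma~\ref{lem:height}(a) and (d), every score is therefore at most
	$$ (N-1)(\alpha+\delta)n + \frac{n}{2} \; \leq \; A := Nn\left( \alpha+\delta+\frac1N \right). $$
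Let $K$ be the sum of $q(x,y)q(y,z)q(z,x)$ over all $c \in [k]$ and all $(x,y,z) \in V_c^3$. The sizes of the sets $V_c$ add up to $Nn$, and the function $m \mapsto (m-A)_+^3$ is convex. So Lemma~\ref{lem:tournament} gives
	$$ K \; \geq \; \sum_{c=1}^k \big( |V_c|-A \big)_+^3 \; \geq \; k \left( \frac{Nn}{k} - A \right)_+^3. $$
To bound $K$ from above, we divide its terms into two kinds.
\begin{itemize}
\item If $x,y,z$ belong to three different words, then the term is at most $\omega(x,y,z)$. Each such triple occurs for at most one $c$, so by \eqref{eq:total} these terms contribute at most $N^3n^3(\alpha+\frac32\delta)^3$.
\item There are at most $3N^2n^3$ other triples, and each contributes at most $1$.
\end{itemize}
Comparing the two bounds on $K$ and dividing by $N^3n^3$ completes the proof.
\end{proof}

Suppose that $\alpha$ is fixed, and that the hypothesis of Lemma~\ref{lem:excess} can be met for every $N \geq 3$ and every $\delta>0$. Then $k(\frac1k-\alpha)_+^3 \leq \alpha^3$. Hence $k^{1/3}(\frac1k-\alpha) \leq \alpha$, which rearranges to
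	\begin{equation}
	\label{eq:alpha}
	\alpha \; \geq \; \frac{1}{k+k^{2/3}} \; = \; \frac{\lambda_k}{2}.
	\end{equation}

\section{Lower Bound for the Expectation}

We now supply the second ingredient of Theorem~\ref{thm:source}. In this section $\nu$ is an ergodic source, $\xi$ and $\eta$ are independent samples from $\nu$, and $\alpha = \gamma(\nu)/2$. Note that $0 \leq \alpha \leq \frac12$. The first lemma is the usual shape argument from percolation theory. The symmetry between $\xi$ and $\eta$ is what allows us to use the same $\alpha$ for both words.

\begin{lem}
\label{lem:shape}
For any positive integers $a$ and $b$, there is a constant $f(a,b) \leq \alpha(a+b)$ such that, almost surely,
	$$ \frac1m \LCS\big( \xi(0,am],\,\eta(0,bm] \big) \rightarrow f(a,b) \qquad \mbox{as } m \rightarrow \infty. $$
\end{lem}
\begin{proof}
Let $Z_m = \LCS(\xi(0,am],\eta(0,bm])$. The map $T(\xi,\eta) = (S^a\xi,S^b\eta)$ preserves $\nu \times \nu$, and $Z_{m+m'} \geq Z_m + Z_{m'} \circ T^m$ by Proposition~\ref{prop:basic}. So $Z_m/m$ converges almost surely, by Kingman's theorem.

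Put $Z(\xi,\eta) = \limsup_m Z_m/m$. Replacing $\xi$ by $S\xi$, or $\eta$ by $S\eta$, changes $Z_m$ by at most $1$, and so does not change $Z$. By ergodicity, for each fixed $\eta$ the function $Z(\cdot,\eta)$ is almost surely equal to its mean. This mean is an $S$-invariant function of $\eta$, so it too is almost surely constant. By Fubini's theorem, $Z$ is almost surely equal to a constant $f(a,b)$. By bounded convergence, $f(a,b) = \lim_m \E[Z_m]/m$.

Since $\xi$ and $\eta$ have the same distribution, $f(a,b)=f(b,a)$. Now cut $\xi(0,(a+b)m]$ into pieces of lengths $am$ and $bm$, and cut $\eta(0,(a+b)m]$ into pieces of lengths $bm$ and $am$, in these orders. Proposition~\ref{prop:basic} and the invariance of $\nu$ give
	$$ 2f(a,b) = f(a,b)+f(b,a) \leq (a+b)\gamma(\nu) = 2\alpha(a+b). $$
This is the required bound.
\end{proof}

\begin{lem}
\label{lem:samples}
Let $M$ be a fixed positive integer. With probability tending to $1$ as $m \rightarrow \infty$,
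	$$ D_\alpha\big( \xi(0,Mm],\,\eta(0,Mm] \big) \leq 3m. $$
\end{lem}
\begin{proof}
Cut each of the two words into $M$ parts of length $m$, and call a non-empty subword \emph{whole} if it is a union of consecutive parts. Consider a whole subword $u$ of the first word and a whole subword $v$ of the second, of lengths $am$ and $bm$. By the invariance of $\nu$, the random variable $\LCS(u,v)$ has the same distribution as $\LCS(\xi(0,am],\eta(0,bm])$. There are at most $M^4$ choices for the positions of $u$ and $v$. So by Lemma~\ref{lem:shape}, with probability tending to $1$, all of them satisfy
	$$ \LCS(u,v) \leq \alpha\big( |u|+|v| \big) + m. $$
Assume that this happens. Any non-empty subwords $u'$ and $v'$ lie in whole subwords $u$ and $v$ with $|u| \leq |u'|+2m$ and $|v| \leq |v'|+2m$. Hence
	$$ \LCS(u',v') \leq \alpha\big( |u'|+|v'| \big) + 4\alpha m + m \leq \alpha\big( |u'|+|v'| \big) + 3m. $$
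The same bound is trivial if $u'$ or $v'$ is empty.
\end{proof}

Given $N \geq 3$ and $\delta>0$, choose $M \geq 3/\delta$ and take the first $n=Mm$ letters of each of $N$ independent samples from $\nu$. By Lemma~\ref{lem:samples} and the union bound, if $m$ is large then with positive probability every two of these words have $\alpha$-excess at most $\delta n$. So \eqref{eq:alpha} applies, and $\gamma(\nu) = 2\alpha \geq \lambda_k$. This proves Theorem~\ref{thm:source}.

\section{Upper Bound for the Threshold}

It remains to pass from sources to codes, which we do in Lemma~\ref{lem:codes}. We first show that a typical codeword resembles its own shifts. We then use the pigeonhole principle to find a second codeword which can stand in for those shifts.

\begin{defn}
For positive integers $L$ and $W$, and a sequence $\xi \in [k]^{\N}$, let
	$$ F_{L,W}(\xi) \; := \; \frac{1}{WL} \sum_{d=1}^{W} \LCS\big( \xi(0,L],\, \xi(d,d+L] \big). $$
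\end{defn}

This function takes values in $[0,1]$, and depends only on the first $W+L$ letters of $\xi$.

\begin{lem}
\label{lem:shifts}
Let $\mu$ be a source, not necessarily ergodic, and let $\eps>0$. There is an $L$ such that $\E_\mu[F_{L,W}] > \lambda_k-\eps$ for all sufficiently large $W$.
\end{lem}
\begin{proof}
First let $\nu$ be ergodic and fix $L$. By Birkhoff's theorem, for $\nu$-almost every $\xi$,
	$$ \lim_{W \rightarrow \infty} F_{L,W}(\xi) = \frac1L \int \LCS\big( \xi(0,L],\,\eta(0,L] \big) \, d\nu(\eta). $$
By bounded convergence, $\E_\nu[F_{L,W}] \rightarrow \gamma_L(\nu)$. Now let $\mu = \int \nu \, d\pi(\nu)$ be the ergodic decomposition of $\mu$. Two more applications of bounded convergence give
	$$ \lim_{L \rightarrow \infty} \lim_{W \rightarrow \infty} \E_\mu[F_{L,W}] = \lim_{L \rightarrow \infty} \int \gamma_L(\nu) \, d\pi(\nu) = \int \gamma(\nu) \, d\pi(\nu). $$
The last integral is at least $\lambda_k$ by Theorem~\ref{thm:source}.
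\end{proof}

For $u \in [k]^n$, let $\bar{u} = uuu\cdots$ be its periodic extension, and put
	$$ \bar{F}_{L,W}(u) := \frac1n \sum_{i=0}^{n-1} F_{L,W}(S^i \bar{u}). $$
Given a positive integer $B$, a \emph{block} is one of the sets $\{bB, bB+1, \ldots, bB+B-1\}$ with $0 \leq b < \lceil n/B \rceil$. The \emph{$(L,B)$-profile} of $u$ records, for each block and each $w \in [k]^L$, the number of $j$ in the block with $\bar{u}(j,j+L]=w$.

\begin{lem}
\label{lem:profile}
Let $n \geq W+L$. If $u,v \in [k]^n$ have the same $(L,B)$-profile, then
	$$ \LCS(u,v) \; \geq \; \left( \bar{F}_{L,W}(u) - \frac{2B}{W} \right) n - W - L. $$
\end{lem}
\begin{proof}
For $v' \in \{u,v\}$, consider the sum
	$$ G(v') := \sum_{i=0}^{n-W-L} \; \sum_{d=1}^{W} \LCS\big( u(i,i+L],\; v'(i+d,i+d+L] \big). $$
Since $F_{L,W} \leq 1$, we have
	\begin{equation}
	\label{eq:G1}
	G(u) \; = \; WL \sum_{i=0}^{n-W-L} F_{L,W}(S^i\bar{u}) \; \geq \; WL \big( n\bar{F}_{L,W}(u) - W - L \big).
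	\end{equation}
Fix $i$. The values of $i+d$ form an interval, which consists of complete blocks and at most $2B$ further values. Since the profiles agree, each complete block makes the same contribution to $G(u)$ as to $G(v)$. Every term lies between $0$ and $L$, so
	\begin{equation}
	\label{eq:G2}
	G(v) \; \geq \; G(u) - 2BLn.
	\end{equation}
Now fix instead $d$ and the residue of $i$ modulo $L$. The corresponding subwords $u(i,i+L]$ occupy disjoint intervals of $u$, and the subwords $v(i+d,i+d+L]$ occupy disjoint intervals of $v$, in the same order. By Proposition~\ref{prop:basic}, these terms add up to at most $\LCS(u,v)$. There are $WL$ choices of $d$ and the residue, so $G(v) \leq WL \cdot \LCS(u,v)$. Together with \eqref{eq:G1} and \eqref{eq:G2}, this proves the lemma.
\end{proof}

\begin{lem}
\label{lem:codes}
Let $R>0$ and $\eps>0$. If $n$ is sufficiently large, then every code $C \subseteq [k]^n$ with $|C| \geq 2^{Rn}$ satisfies
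	$$ \LCS(C) \geq (\lambda_k-\eps)n. $$
\end{lem}
\begin{proof}
Suppose that there is a counterexample $C_n$ for infinitely many $n$. Let $\mu_n$ be the distribution of $S^i\bar{u}$, where $u \in C_n$ and $i \in \{0,\ldots,n-1\}$ are independent and uniform. Then $\mu_n$ is a source. The space $[k]^{\N}$ is compact and $S$ is continuous, so after passing to a subsequence we may assume that $\mu_n$ converges weakly to a source $\mu$. We now choose three constants, in the following order.
\begin{itemize}
\item Choose $L$ by applying Lemma~\ref{lem:shifts} to $\mu$ and $\eps/2$.
\item Choose $B$ so large that $(B+1)^{k^L} \leq 2^{RB/2}$.
\item Choose $W \geq 8B/\eps$ so large that $\E_\mu[F_{L,W}] > \lambda_k-\eps/2$.
\end{itemize}
Since $F_{L,W}$ depends on finitely many letters, the mean of $\bar{F}_{L,W}(u)$ over $u \in C_n$, which is $\E_{\mu_n}[F_{L,W}]$, tends to $\E_\mu[F_{L,W}]$. The number of possible $(L,B)$-profiles is at most
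	$$ (B+1)^{k^L \lceil n/B \rceil} \leq 2^{R(n+B)/2} = o(|C_n|). $$
So the proportion of codewords which share their profile with no other codeword tends to $0$. As $0 \leq \bar{F}_{L,W} \leq 1$, for large $n$ there are distinct $u,v \in C_n$ with the same profile and with $\bar{F}_{L,W}(u) > \lambda_k-\eps/2$. By Lemma~\ref{lem:profile},
	$$ \LCS(u,v) \; \geq \; \left( \lambda_k - \frac{3\eps}{4} \right) n - W - L. $$
This exceeds $(\lambda_k-\eps)n$ when $n$ is large, contrary to the choice of $C_n$.
\end{proof}

If $p > 1-\lambda_k$, then Lemma~\ref{lem:codes} with $\eps = p-(1-\lambda_k)$ shows that, for each $R>0$, the codes required by Definition~\ref{def:threshold} exist for only finitely many $n$. Hence
	$$ p^*(k) \leq 1 - \frac{2}{k+k^{2/3}}, $$
and with Proposition~\ref{prop:bgh} this completes the proof of Theorem~\ref{thm:threshold}.

\end{document}
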